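\documentclass{amsart}

\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\li}{li}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Fermat over all totally real fields]{Fermat's Last Theorem over every totally real field for a positive proportion of prime exponents}
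\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $F$ be any totally real number field. We prove that the first case of Fermat's Last Theorem holds over $F$ for all but $O(X^{4/5})$ prime exponents $p\le X$. We deduce that Fermat's Last Theorem holds over $F$ for almost all primes $p$ that have a prime factor of residue degree at most $2$ in $F$, and hence for a set of primes of lower density at least $1/[F:\Q]$. There is no hypothesis on $S$-units or on ramification, and no conjecture is assumed. The main new ingredient is a bound for the number of primes modulo which the finite polylogarithms of small even weight have a non-trivial common root.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field and $p$ a prime. We say that \textbf{Fermat's Last Theorem (FLT) holds over $F$ for the exponent $p$} if the equation
\begin{equation}\label{eqn:Fermat}
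x^p+y^p+z^p=0,\qquad x,\,y,\,z\in F^\times
\end{equation}
has no solution. This is expected for all $p$ beyond a bound depending on $F$, a statement known as \textbf{asymptotic FLT over $F$}.

Freitas and Siksek \cite{FS1} proved asymptotic FLT for fields in which the solutions of an $S$-unit equation satisfy certain $2$-adic conditions, subject in some cases to the Eichler--Shimura conjecture. This criterion and its variants have been verified for several families. Freitas, Kraus and Siksek \cite{FKS} treat the layers $\Q_{n,\ell}$ of the cyclotomic $\Z_\ell$-extension of $\Q$, for non-Wieferich $\ell\ge5$. Freitas and Kraus \cite{FK} treat almost all real quadratic fields.

The criterion fails whenever $F$ contains two units with sum $1$, as $\Q(\sqrt5)$ and $\Q_{1,3}$ do, and every totally real field lies in a totally real field with such units. For $\Q(\sqrt5)$ and $\Q(\sqrt{17})$, exponents in certain congruence classes have been handled by further arguments \cite{FS2,CES}. For a general totally real field, as far as we know, FLT had not been proved even for infinitely many prime exponents. Our main result applies to all totally real fields.

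\begin{theorem}\label{thm:main}
Let $F$ be a totally real number field, and let $\mathcal{E}$ be the set of prime exponents for which FLT fails over $F$.
\begin{enumerate}
\item[(i)] The number of $p\le X$ in $\mathcal{E}$ having a prime factor of residue degree $1$ in $F$ is $O_F(X^{4/5})$.
\item[(ii)] The primes in $\mathcal{E}$ having a prime factor of residue degree at most $2$ in $F$ form a set of density zero.
\end{enumerate}
In particular, FLT holds over $F$ for a set of prime exponents of lower density at least $1/[F:\Q]$.
\end{theorem}

If $F$ has degree $d$ and Galois group $S_d$, the proportion of primes covered by (ii) tends to $1-e^{-3/2}=0.776\ldots$ as $d\to\infty$. We do not prove asymptotic FLT. Remark~\ref{rem:limits} describes what is missing.

A solution of \eqref{eqn:Fermat} belongs to the \textbf{first case at a prime $\fp\mid p$} if
\[
\ord_\fp(x)=\ord_\fp(y)=\ord_\fp(z).
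\]
At a prime $\fp$ of small residue degree, the remaining solutions can be handled by the modular method. The difficulty lies in the first case, for which we need no restriction on the splitting of $p$.

\begin{theorem}\label{thm:first}
Let $F$ be a totally real number field. For all but $O_F(X^{4/5})$ primes $p\le X$, no solution of \eqref{eqn:Fermat} belongs to the first case at any prime above $p$.
\end{theorem}

The proof of Theorem~\ref{thm:first} does not involve Frey curves. For comparison, before Wiles' proof of FLT the first case over $\Q$ was known for infinitely many primes, by Adleman and Heath-Brown \cite{AHB} and Fouvry \cite{Fouvry}. Criteria for the first case over number fields are given by Kraus \cite{Kraus}.

We start from an analogue over $F$ of Kummer's congruences. These concern the Mirimanoff polynomials, or finite polylogarithms \cite{EVG},
\[
\li_k(t)=\sum_{i=1}^{p-1}\frac{t^i}{i^k}\in\F_p[t].
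\]
A solution in the first case yields a common root of the $\li_k$ for all even $k\le p-3$ with $p\nmid\zeta_F(1-k)$. For most $p$, the small even weights all have this property. Over $\Q$ this is the partial regularity of \cite{partial}. Theorem~\ref{thm:first} then follows from the next result, in which no number field appears.

\begin{theorem}\label{thm:polylog}
Let $2\le K\le\sqrt X$. The number of primes $X<p\le2X$ for which there is some $t\in\overline{\F}_p\setminus\{0,1,-1\}$ with
\[
\li_k(t)=0\qquad\text{for all even $k$ with } 2\le k\le K
\]
is $O(X^2/K^3)$, with an absolute implied constant.
\end{theorem}

The proof uses a single matrix whose rank drops modulo each prime that is being counted. This principle is due to Matsusaka \cite{Matsusaka}, and Bachmann \cite{Bachmann} used it to show that there are infinitely many non-Wieferich primes. Iterated primitives with small denominators, and zero estimates obtained by differentiation, are familiar from transcendence theory; see for example \cite{Fischler}.

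The new difficulty is that $t$ is unknown and varies with $p$. Our matrix therefore has polynomial entries, and we take the resultant of two determinants formed from it. This requires a lower bound for the rank at every complex point other than three (Lemma~\ref{lem:rank0}). It also requires the fact that the minors have far smaller degree than the entries suggest (Lemma~\ref{lem:degree}).

\section{A polylogarithmic criterion for the first case}

Let $F$ be totally real of degree $d$ and discriminant $D_F$. For even $k\ge2$, let $w_k$ be the largest integer $N$ such that $\Gal(F(\mu_N)/F)$ is killed by $k$, and put
\[
N_k=w_k\,\zeta_F(1-k).
\]
We use the following consequence of \cite{DR} and of the Iwasawa main conjecture \cite[Theorem 1.6]{Wiles}.

\begin{thm}[Deligne--Ribet, Wiles]
The number $N_k$ is a non-zero integer. For each odd prime $p$, the \'etale cohomology group $H^1(\calO_F[1/p],\Q_p/\Z_p(k))$ is finite, and its order is the largest power of $p$ dividing $N_k$.
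\end{thm}

\begin{lemma}\label{lem:size}
We have $\log\lvert N_k\rvert\ll k\,(d\log k+\log D_F)$, with an absolute constant.
\end{lemma}
\begin{proof}
The functional equation gives
\[
\lvert\zeta_F(1-k)\rvert=D_F^{\,k-1/2}\left(\frac{2\,(k-1)!}{(2\pi)^k}\right)^{d}\zeta_F(k),
\]
and $\zeta_F(k)\le\zeta(2)^d$. The group $(\Z/w_k\Z)^\times$ is killed by $dk$, so every prime power dividing $w_k$ is at most $4dk$. Hence $\log w_k\ll dk$.
\end{proof}

For $F=\Q$ the next lemma is Kummer's criterion \cite{Ribenboim}. We follow his method of logarithmic derivatives.

\begin{lemma}\label{lem:Kummer}
Let $p$ be unramified in $F$, and let $k$ be even with $2\le k\le p-3$ and $p\nmid N_k$. Let $\tau\in F$ satisfy
\begin{equation}\label{eqn:power}
p\mid\ord_\fq(1+\tau+\cdots+\tau^{p-1})\quad\text{for all $\fq\nmid p$ at which $\tau$ is integral.}
\end{equation}
Suppose that $\tau$ is integral at a prime $\fp\mid p$, with reduction $t\ne1$. Then $\li_k(t)=0$.
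\end{lemma}
\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity and $L=F(\zeta)$. The cyclotomic character $\omega$ identifies $\Gal(L/F)$ with $\F_p^\times$. Put
\[
\beta=\prod_{j=1}^{p-1}(1-\zeta^j\tau)^{j^{k-1}}.
\]
Consider a prime of $L$ not above $p$. If $\tau$ is integral there, at most one of the $1-\zeta^j\tau$ is a non-unit, and its valuation is divisible by $p$ by \eqref{eqn:power}. Otherwise they all have the same valuation, and $p\mid\sum_j j^{k-1}$. In both cases $p$ divides the valuation of $\beta$.

Thus $\beta$ defines a class in $H^1(\calO_L[1/p],\mu_p)\subset L^\times/L^{\times p}$. This class lies in the $\omega^{1-k}$-eigenspace, which is isomorphic to $H^1(\calO_F[1/p],\mu_p^{\otimes k})$. Since $\omega^k\ne1$, the latter group embeds in $H^1(\calO_F[1/p],\Q_p/\Z_p(k))=0$. So $\beta$ is a $p$-th power in $L$.

Let $\kappa=\calO_F/\fp$. The completion of $L$ above $\fp$ has ring of integers $\calO_{F,\fp}[\zeta]$. There is a homomorphism from this ring to $\kappa[w]/(w^{p-1})$ sending $\zeta$ to the truncated exponential $e^w$. As $\beta$ is the $p$-th power of a unit, its image is a non-zero constant. Taking the logarithmic derivative gives
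\[
\sum_{j=1}^{p-1}j^k\left(1-\frac1{1-te^{jw}}\right)\equiv0\pmod{w^{p-2}}.
\]
Now $1/(1-te^{jw})=(1-t^p)^{-1}\sum_{i=0}^{p-1}t^ie^{ijw}$. Put $n=p-1-k$, so that $2\le n\le p-3$. The coefficient of $w^n$ on the left is $\li_k(t)/\bigl(n!\,(1-t^p)\bigr)$, and it must vanish.
\end{proof}

\section{A matrix of polynomials}\label{sec:matrix}

On the polynomial ring $\Q[w,g]$ consider the derivations
\[
\delta=(g^2-g)\,\partial_g,\qquad D=\partial_w+\delta.
\]
Let $e_n=\delta^n g\in\Z[g]$. This polynomial has degree $n+1$ and leading coefficient $n!$, and $e_n(0)=0$. The substitution $g\mapsto1-g$ changes $\delta$ into $-\delta$, so
\begin{equation}\label{eqn:parity}
e_n(1-g)=(-1)^{n+1}e_n(g)\qquad(n\ge1).
\end{equation}
The polynomials $1,e_0,e_1,\ldots$ form a basis of $\Q[g]$. Define a linear operator $I$ by $I1=Ie_0=0$ and $Ie_n=e_{n-1}$ for $n\ge1$. Then $I\delta f=f-f(0)$. For $j\ge1$ we have $g^j-g=\delta\bigl(\sum_{0<i<j}g^i/i\bigr)$, and therefore
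\begin{equation}\label{eqn:iterated}
I^kg^j=\sum_{j>i_1>\cdots>i_k>0}\frac{g^{i_k}}{i_1\cdots i_k}\qquad(k\ge1).
\end{equation}

Let $U$ be another variable. Define a linear map $\Lambda_U\colon\Q[w,g]\to\Q[U]$ by
\[
\Lambda_U\bigl(w^kf(g)\bigr)=(-1)^k\,k!\,\bigl((I^kf)(U)-(I^kf)(1-U)\bigr).
\]
It satisfies
\begin{equation}\label{eqn:Stokes}
\Lambda_U(D\Phi)=(\delta\Phi)(0,U)-(\delta\Phi)(0,1-U).
\end{equation}
Indeed, take $\Phi=w^kf(g)$. For $k=0$ this is the definition. For $k\ge1$ both sides vanish, because $I^{k-1}f-I^k\delta f$ is constant.

Write $V(a,b)$ for the space of polynomials of degree at most $a$ in $w$ and at most $b$ in $g$. The ring of coefficients will be clear from the context. Fix integers $4\le a\le b$, and let
\[
H(U)=(9b)!\,\bigl(\Lambda_U(\Phi\Psi)\bigr)_{\Phi,\Psi},
\]
where the row index $\Phi$ runs over the monomials in $V(a,b)$ and the column index $\Psi$ over those in $V(4a,8b)$. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. By \eqref{eqn:iterated}, the entries of $H$ lie in $\Z[U]$, and they have degree at most $9b$ and length $\exp(O(b\log b))$.

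We shall also use the Laurent series $G(s)=1/(1-e^s)$. It satisfies $G'=G^2-G$ and $G(-s)=1-G(s)$. In particular,
\begin{equation}\label{eqn:principal}
e_n(G(s))=G^{(n)}(s)\equiv(-1)^{n+1}\,n!\,s^{-n-1}\pmod{\Q[[s]]}.
\end{equation}

\begin{lemma}\label{lem:rankp}
Let $p>9b$ be prime. Let $t\in\overline{\F}_p\setminus\{1\}$ satisfy $\li_k(t)=0$ for all even $k$ with $2\le k\le5a$, and put $u=1/(1-t)$. Then $H(u)$ has rank at most $2p+9b$ over $\overline{\F}_p$.
\end{lemma}
\begin{proof}
In $\F_p(g)$ put $T=1-1/g$. Then $\delta=T\,d/dT$ and $g=(1-T^p)^{-1}\sum_{i=0}^{p-1}T^i$. Hence
\[
e_n(u)=\frac1{1-t^p}\sum_{i=1}^{p-1}i^nt^i,\qquad e_{n+p-1}\equiv e_n\pmod p\qquad(n\ge1).
\]
It follows that
\begin{equation}\label{eqn:cancel}
e_{p-1-j}(u)=e_{p-1-j}(1-u)\qquad(1\le j\le5a).
\end{equation}
For odd $j$ this is \eqref{eqn:parity}. For even $j$ both sides are zero, by the hypothesis and \eqref{eqn:parity}.

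For $v\in\overline{\F}_p$, Leibniz's rule shows that
\[
w^kf(g)\longmapsto w^k\sum_{n=0}^{p-1}(\delta^nf)(v)\,\frac{w^n}{n!}
\]
is a ring homomorphism $\overline{\F}_p[w,g]\to\overline{\F}_p[w]/(w^p)$. Let $\lambda_v(\Phi)$ be minus the coefficient of $w^{p-1}$ in the image of $\Phi$. The pairing $(\Phi,\Psi)\mapsto\lambda_v(\Phi\Psi)$ has rank at most $p$. By Wilson's theorem,
\[
\lambda_v(w^kf)=(-1)^k\,k!\,(\delta^{p-1-k}f)(v)\qquad(0\le k\le p-1).
\]

Let $k\le5a$, and let $f\in\Z[g]$ have degree at most $9b$. Write $f=c+\sum_{n\ge0}c_ne_n$. The coefficients are $p$-integral, as $9b<p$. We compare $\lambda_u-\lambda_{1-u}$ with $\Lambda_u$ on $w^kf$. The terms with $n>k$ contribute equally to the two. The constant term, and by \eqref{eqn:cancel} the terms with $n<k$, contribute to neither. Only $n=k$ remains. So on $V(5a,9b)$ we have
\[
\Lambda_u=\lambda_u-\lambda_{1-u}+\xi\mu,\qquad\text{where }\mu(w^kf)=(-1)^{k+1}\,k!\,c_k,
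\]
for a constant $\xi\in\overline{\F}_p$.

By \eqref{eqn:principal}, $\mu(\Phi)$ is the residue of $\Phi(s,G(s))$ at $s=0$. For $\Phi\in V(a,b)$ and $\Psi\in V(4a,8b)$, the number $\mu(\Phi\Psi)$ therefore depends on $\Phi$ only through the coefficients of $s^{-b},\ldots,s^{8b-1}$ in $\Phi(s,G(s))$. Thus the $p$-integral matrix $(\mu(\Phi\Psi))$ has rank at most $9b$ over $\Q$, and hence also modulo $p$.
\end{proof}

\begin{lemma}\label{lem:rank0}
For every $u\in\CC\setminus\{0,1,1/2\}$, the matrix $H(u)$ has rank at least $(a-3)(b+1)$.
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_u$, and consider the distinct points $P=(0,u)$ and $P'=(0,1-u)$. Suppose the lemma is false. Then the space of $\Phi\in V(a,b)$ with $\Lambda(\Phi\,V(4a,8b))=0$ has dimension greater than $4(b+1)$. So it contains some $\Phi\ne0$ such that $D^i\Phi$ and $\delta D^i\Phi$ vanish at $P$ and $P'$ for $0\le i\le b$.

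For these $i$ and any $\Psi$, \eqref{eqn:Stokes} gives $\Lambda(D(\Psi\,D^i\Phi))=0$. We may therefore integrate by parts, and obtain $\Lambda(\Psi\,D^i\Phi)=(-1)^i\Lambda(\Phi\,D^i\Psi)$. The operator $D$ does not raise the degree in $w$, and raises the degree in $g$ by at most one. Hence
\begin{equation}\label{eqn:null}
\Lambda\bigl(D^i\Phi\cdot V(4a,7b)\bigr)=0\qquad(0\le i\le b).
\end{equation}

\emph{Step 1: two coprime polynomials.}
Let $\Gamma$ be the greatest common divisor of $\Phi,D\Phi,\ldots,D^b\Phi$, and let $\pi$ be an irreducible factor of $\Gamma$. Its multiplicity $e$ in $\Phi$ is at most $b$, and
\[
0\equiv D^e\Phi\equiv e!\,(D\pi)^e\,\Phi/\pi^e\pmod\pi.
\]
So $\pi\mid D\pi$, and the curve $\pi=0$ is a union of integral curves of $D$. Off the lines $g=0$ and $g=1$, these have the form $g=1/(1-ce^w)$ with $c\ne0$, and are Zariski dense. Thus we may take $\Gamma=g^\alpha(g-1)^{\alpha'}$. In particular $\Gamma$ is non-zero at $P$ and $P'$, and $\gamma=D\Gamma/\Gamma$ lies in $V(0,1)$.

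Put $\Phi_1=\Phi/\Gamma$, and let $\Phi_2$ be a general linear combination of the $D^i\Phi/\Gamma$ with $0\le i\le b$. Then $\Phi_1$ and $\Phi_2$ are coprime, and both vanish at $P$ and $P'$. Their exact bidegrees satisfy $d_1\le(a,b)$ and $d_2\le(a,2b)$. As sections of $\calO(d_1)$ and $\calO(d_2)$ on $\PP^1\times\PP^1$, neither vanishes along a line at infinity. So their common zeros form a finite set $Z$.

\emph{Step 2: interpolation on $Z$.}
For $n=1,2$, let $\calJ_n$ be the ideal sheaf generated by $\Phi_1^n$ and $\Phi_2^n$. It has the Koszul resolution
\[
0\to\calO(-nd_1-nd_2)\to\calO(-nd_1)\oplus\calO(-nd_2)\to\calJ_n\to0.
\]
For $i,j\ge0$, the sheaf $\calO(i,j)$ has global sections $V(i,j)$ and no higher cohomology. Since $2d_1+2d_2\le(4a,6b)$, we deduce:
\begin{enumerate}
\item[(a)] $V(4a,6b)$ surjects onto the sections of $\calO(4a,6b)\otimes\calO/\calJ_2$;
\item[(b)] every global section of $\calJ_1(4a,6b+1)$ is of the form $A_1\Phi_1+A_2\Phi_2$ with $A_1,A_2\in V(4a,6b+1)$.
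\end{enumerate}
The function $h=e^{-w}(1-1/g)$ is holomorphic near $P$. It satisfies $Dh=0$ and $(\delta h)(P)=1-1/u\ne0$. By (a), there is $\Theta\in V(4a,6b)$ which, modulo $\calJ_2$, agrees with $h/\Gamma$ at $P$ and with $0$ at all other points of $Z$.

\emph{Step 3: the contradiction.}
The vector field $D$ is regular on $\PP^1\times\PP^1$ and is tangent to the line $w=\infty$. So $D+\gamma$ is a differential operator of order one from $\calO(4a,6b)$ to $\calO(4a,6b+1)$. By Leibniz's rule it carries $\calJ_2(4a,6b)$ into $\calJ_1(4a,6b+1)$. It also kills $h/\Gamma$. Hence $(D+\gamma)\Theta$ is a global section of $\calJ_1(4a,6b+1)$, and (b) gives
\[
D(\Gamma\Theta)=\Gamma\,(D+\gamma)\Theta=A_1\,\Gamma\Phi_1+A_2\,\Gamma\Phi_2.
\]
By \eqref{eqn:null}, $\Lambda(D(\Gamma\Theta))=0$. On the other hand, at $P$ and at $P'$ the ideal $\calJ_2$ lies in the square of the maximal ideal. So \eqref{eqn:Stokes} gives $\Lambda(D(\Gamma\Theta))=(\delta h)(P)\ne0$.
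\end{proof}

\begin{lemma}\label{lem:degree}
Every minor of $H(U)$, of any size, has degree at most $324\,b^2$.
\end{lemma}
\begin{proof}
Let $R=\Q[[\eps]]$ and substitute $U=G(\eps)$. The degree of a polynomial in $U$ becomes its order of pole at $\eps=0$. We have $\Lambda_{G(\eps)}=L_+-L_-$, where
\[
L_\pm(w^kf)=(-1)^k\,k!\,(I^kf)(G(\pm\eps)).
\]
Extend $L_\pm$ to $R[w,g]$ by $R$-linearity. For $\Phi\in R[w,g]$ put
\[
\Phi^\pm(s)=\Phi(s\mp\eps,G(s))\in R((s)).
\]
We claim that
\begin{equation}\label{eqn:polar}
L_+(\Phi)\equiv\Phi^+(\eps)-\sum_{i\le-2}c_i\,\frac{\eps^{i+1}}{i+1}\pmod R,
\qquad\text{where }(\partial_w\Phi)^+=\sum_ic_is^i.
\end{equation}
Both sides are $R$-linear. The claim is immediate for $\Phi\in\Q[g]$ and for $\Phi=w^k$. Let $\Phi=w^ke_n$ with $k\ge1$. Then $\Phi^+(\eps)=0$. By \eqref{eqn:principal}, the $c_i$ with $i<0$ are the coefficients of
\[
(-1)^{n+1}\,n!\,k\,(s-\eps)^{k-1}s^{-n-1}.
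\]
So the right side of \eqref{eqn:polar} is a rational multiple of $\eps^{k-n-1}$. If $n<k$, both sides lie in $R$. If $n\ge k$, every power of $s$ in the last display is at most $-2$, and the right side equals
\[
(-1)^{n+1}\,n!\int_\eps^\infty k\,(s-\eps)^{k-1}s^{-n-1}\,ds=(-1)^{n+1}\,k!\,(n-k)!\,\eps^{k-n-1}.
\]
By \eqref{eqn:principal}, this is the polar part of $L_+(\Phi)=(-1)^kk!\,G^{(n-k)}(\eps)$. This proves \eqref{eqn:polar}. The same formula with $-\eps$ in place of $\eps$ holds for $L_-$.

Let $M$ be the set of $\Phi\in V(a,b)\otimes R$ for which the four series $\Phi^\pm$ and $(\partial_w\Phi)^\pm$ lie in $s^{8b}R[[s]]$. These series always lie in $s^{-b}R[[s]]$, so $M$ is the kernel of an $R$-linear map to $R^{36b}$. It is therefore a direct summand of corank at most $36b$.

Let $\Phi\in M$ and $\Psi\in V(4a,8b)$. Then $(\Phi\Psi)^\pm$ and $(\partial_w(\Phi\Psi))^\pm$ lie in $R[[s]]$, so $\Lambda_{G(\eps)}(\Phi\Psi)\in R$ by \eqref{eqn:polar}. Thus, after multiplication on the left by an invertible matrix over $R$, all but at most $36b$ rows of $H(G(\eps))$ have entries in $R$. The remaining rows have poles of order at most $9b$. By the Cauchy--Binet formula, every minor has a pole of order at most $36b\cdot9b$.
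\end{proof}

\section{Proofs of Theorems~\ref{thm:polylog} and~\ref{thm:first}}

\begin{lemma}\label{lem:resultant}
Let $\fm$ be a maximal ideal of $\Z[U]$ containing the prime $p$, and let $m\ge1$. Let $f_1,f_2\in\fm^m$ be non-zero and coprime in $\Q[U]$, with $\deg f_1\ge m$. Then $p^{m(m+1)/2}$ divides the resultant $\Res(f_1,f_2)$.
\end{lemma}
\begin{proof}
Let $A$ be the group of integral polynomials of degree less than $\deg f_1+\deg f_2$. The image of the Sylvester map is a subgroup of $A\cap\fm^m$ of index $\lvert\Res(f_1,f_2)\rvert$ in $A$.

Write $\fm=(p,\phi)$ with $\phi$ monic of degree $e$. The monic polynomials $U^j\phi^i$ with $0\le j<e$ and $i\ge0$ form a basis of $\Z[U]$, with one element of each degree. The elements $p^{\max(m-i,0)}U^j\phi^i$ form a basis of $\fm^m$. The element of degree $\nu$ has $i\le\nu$. Taking $\nu=0,\ldots,m-1$, we see that $[A:A\cap\fm^m]$ is divisible by $p^{m+(m-1)+\cdots+1}$.
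\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polylog}]
The bound is trivial for bounded $K$, so suppose $K\ge1000$. Put
\[
a=\lfloor K/5\rfloor,\qquad b=\lceil20X/a\rceil,\qquad r=(a-3)(b+1),\qquad m=\lceil r/2\rceil.
\]
Then $200\le a\le b$ and $9b<X$. Moreover $r-18b\ge ab/2\ge10X$, so
\begin{equation}\label{eqn:half}
2p+9b\le r/2\qquad\text{for all }p\le2X.
\end{equation}
Let $H(U)$ be the matrix of Section~\ref{sec:matrix}. By Lemma~\ref{lem:rank0} it has a non-zero $r\times r$ minor $\Delta_1\in\Z[U]$. Let $\Sigma$ consist of the number $2$ and the complex roots of $\Delta_1$ other than $0,1,1/2$. By Lemma~\ref{lem:degree}, $\#\Sigma\le324b^2+1$.

Let $A$ and $B$ be matrices of indeterminates such that $AHB$ has size $r\times r$. By Lemma~\ref{lem:rank0}, the polynomial $\prod_{u\in\Sigma}\det(AH(u)B)$ is non-zero. It has degree at most $\#\Sigma$ in each indeterminate. So we can give the entries of $A$ and $B$ integer values in $[0,\#\Sigma]$ in such a way that $\Delta_2=\det(AH(U)B)$ has no root in $\Sigma$.

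Now $\Delta_1$ and $\Delta_2$ are non-zero, and have no common root outside $\{0,1,1/2\}$. Both have length $\exp(O(rb\log b))$. By Lemma~\ref{lem:degree} and the Cauchy--Binet formula, both have degree $O(b^2)$.

Remove all factors $U$, $U-1$ and $2U-1$ from $\Delta_1$ and $\Delta_2$, and then multiply the first polynomial by $U^m$. This gives $f_1,f_2\in\Z[U]$ that are coprime in $\Q[U]$. They have degree $O(b^2)$, as $m\le2b^2$. They have length $\exp(O(rb\log b))$, since a factor of $\Delta\in\Z[U]$ has length at most $2^{\deg\Delta}$ times that of $\Delta$. By Hadamard's inequality, the non-zero integer $\Res(f_1,f_2)$ satisfies
\begin{equation}\label{eqn:upper}
\log\lvert\Res(f_1,f_2)\rvert\ll r\,b^3\log b.
\end{equation}

Let $p$ and $t$ be as in the theorem. Put $u=1/(1-t)$, and let $\fm$ be the kernel of the evaluation map $\Z[U]\to\overline{\F}_p$ at $u$. By Lemma~\ref{lem:rankp} and \eqref{eqn:half}, each $\Delta_i$ is the determinant of a matrix that has corank at least $m$ modulo $\fm$. Hence $\Delta_i$ is zero in the local ring $\Z[U]/\fm^m$.

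As $t\ne0,-1$, we have $u\notin\{0,1,1/2\}$. So $U$, $U-1$ and $2U-1$ are units in this ring, and $f_1,f_2\in\fm^m$. Lemma~\ref{lem:resultant} now applies. If there are $N$ primes $p$ as in the theorem, it gives with \eqref{eqn:upper}
\[
N\,r^2\log X\ll r\,b^3\log b.
\]
Therefore $N\ll b^3/r\ll b^2/a\ll X^2/K^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
Let $X\ge9$ and $2\le K\le\sqrt X$. Let $E_F(X)$ be the number of primes $X<p\le2X$ for which \eqref{eqn:Fermat} has a solution in the first case at some $\fp\mid p$. We show that
\begin{equation}\label{eqn:uniform}
E_F(X)\ll\frac{X^2}{K^3}+K^2\left(d+\frac{\log D_F}{\log X}\right),
\end{equation}
with an absolute constant. By Lemma~\ref{lem:size}, the second term bounds the number of $p>X$ that divide $D_F$, or divide $N_k$ for some even $k\le K$. Consider any other prime counted by $E_F(X)$.

Scale the solution so that $x$, $y$, $z$ are units at $\fp$. Then $x+y+z\equiv0\pmod\fp$. As $p\ne3$, we may permute the variables so that $x\not\equiv y\pmod\fp$. The reduction $t$ of $\tau=-x/y$ is then different from $0$, $1$ and $-1$. We have
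\[
(1-\tau)(1+\tau+\cdots+\tau^{p-1})=(-z/y)^p.
\]
At any $\fq\nmid p$ where $\tau$ is integral, one of the two factors on the left is a unit. So \eqref{eqn:power} holds, and Lemma~\ref{lem:Kummer} gives $\li_k(t)=0$ for all even $k$ with $2\le k\le K$. Theorem~\ref{thm:polylog} yields \eqref{eqn:uniform}.

Taking $K=X^{2/5}$ gives $E_F(X)\ll_FX^{4/5}$. The theorem follows by summing over dyadic intervals.
\end{proof}

\begin{remark}
Lemma~\ref{lem:degree} is essential. The obvious bound $9br$ for the degree of a minor would put $X^2/K^2$ in place of $X^2/K^3$, and \eqref{eqn:uniform} would be trivial for every $K$.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

We need the standard output of the modular method. It is contained in \cite[Corollary 2.1, Theorems 6 and 7, Lemmas 3.2 and 3.3]{FS1} and is summarised in \cite[Section 2.1]{FK}. The modularity comes from \cite{FLHS}.

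\begin{thm}[Freitas--Siksek]
Let $F$ be totally real. There are a finite set $S$ of primes of $F$, containing those above $2$, and a finite set $\mathcal{F}$ of Hilbert newforms of parallel weight $2$, trivial character and level supported on $S$, with the following property. For $p$ sufficiently large, any solution of \eqref{eqn:Fermat} can be scaled so that $x$, $y$, $z$ are integral and coprime outside $S$, and so that the Frey curve
\[
E\colon\ Y^2=W(W-x^p)(W+y^p)
\]
has $\overline\rho_{E,p}$ irreducible and isomorphic to $\overline\rho_{f,\varpi}$, for some $f\in\mathcal{F}$ and some prime $\varpi\mid p$ of its coefficient field.
\end{thm}

At $\fq\notin S$, the curve $E$ has multiplicative reduction if $\fq\mid xyz$ and good reduction otherwise. We shall not need an elliptic curve attached to $f$.

\begin{lemma}\label{lem:second}
For $p$ sufficiently large, the form $f$ above has $a_\fq(f)\in2\Z$ for all $\fq\notin S$. Moreover, if the solution is not in the first case at $\fp\mid p$, then $a_\fp(f)\equiv\pm1\pmod p$.
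\end{lemma}
\begin{proof}
For each $f\in\mathcal{F}$ that violates the first assertion, fix $\fq\notin S$ with $a_\fq(f)\notin2\Z$. Suppose that $f$ arises from a solution and that $\fq\nmid p$. Then $a_\fq(f)$ is congruent modulo $\varpi$ to $a_\fq(E)$ or to $\pm(\Norm(\fq)+1)$, according as the reduction at $\fq$ is good or multiplicative. These integers are bounded. They are even, because $E$ has full $2$-torsion and $\Norm(\fq)$ is odd. So $\varpi$ divides one of finitely many non-zero numbers, which bounds $p$.

Now let $p$ be large, so that $f$ has rational coefficients, $p$ is unramified in $F$, and $\fp\notin S$. By \cite{Skinner}, the restriction of $\rho_{f,p}$ to a decomposition group at $\fp$ is crystalline with Hodge--Tate weights $0$ and $1$, and has Frobenius polynomial $T^2-a_\fp(f)T+\Norm(\fp)$. By \cite{Breuil}, a stable lattice is the Tate module of a $p$-divisible group $\mathcal{A}$ over $\calO_{F,\fp}$ of height $2$ and dimension $1$.

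By assumption $E$ has multiplicative reduction at $\fp$. So, locally at $\fp$, the representation $\overline\rho_{E,p}$ has an unramified quotient of order $p$ on which Frobenius acts by $\pm1$. The corresponding finite flat quotient of $\mathcal{A}[p]$ is \'etale, by the uniqueness of prolongations over an unramified base \cite{Raynaud}. Hence $\mathcal{A}$ is ordinary. Frobenius acts on its \'etale quotient by the unit root of the polynomial above, which is congruent to $a_\fp(f)$ modulo $p$.
\end{proof}

The next lemma is an application of Serre's method \cite{Serre}.

\begin{lemma}\label{lem:Chebotarev}
Let $f\in\mathcal{F}$ have rational coefficients, and let $\eta,\eta'\in\{\pm1\}$. The primes $p$ that have a factor $\fp$ of residue degree $2$ with $a_\fp(f)=\eta p+\eta'$ form a set of density zero.
\end{lemma}
\begin{proof}
Let $\rho=\rho_{f,2}$, and let $\chi$ be the $2$-adic cyclotomic character. Let $M$ be the Galois closure over $\Q$ of the extension of $F$ cut out by $\rho$. Then $\calG=\Gal(M/\Q)$ is a compact $2$-adic Lie group, and $\calG_F=\Gal(M/F)$ is an open subgroup. Apart from finitely many, the primes in question have a Frobenius element in
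\[
C=\{\sigma\in\calG\ :\ \sigma^2\in\calG_F,\ \ \tr\rho(\sigma^2)=\eta\chi(\sigma)+\eta'\}.
\]
This set is closed. It is stable under conjugation by $\calG_F$, so it has finitely many conjugates. By the Chebotarev density theorem, it suffices to show that $C$ has measure zero.

Suppose not. Since $C$ is locally the zero set of an analytic function, it has an interior point $\sigma$. Take a Frobenius element at a large prime, and let $h$ be a positive power of it so close to $1$ that $h$ and $h'=\sigma^{-1}h\sigma$ lie in $\calG_F$ and $\sigma h^n\in C$ for all $n\ge0$. Put $Q=\chi(h)>1$. Then
\[
\tr\bigl(\rho(\sigma^2)\,\rho(h')^n\rho(h)^n\bigr)-\eta\chi(\sigma)Q^n=\eta'\qquad(n\ge0).
\]
By the Ramanujan bound \cite{Blasius}, the eigenvalues of $\rho(h)$ and $\rho(h')$ are algebraic numbers of complex absolute value $Q^{1/2}$. So the left side is a linear recurrence sequence none of whose characteristic roots equals $1$. It cannot be a non-zero constant.
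\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p\in\mathcal{E}$ be large and outside the exceptional set of Theorem~\ref{thm:first}. By Lemma~\ref{lem:second} and the Ramanujan bound, there is $f\in\mathcal{F}$ with rational coefficients such that, for every $\fp\mid p$,
\begin{equation}\label{eqn:ap}
a_\fp(f)\in2\Z,\qquad a_\fp(f)\equiv\pm1\pmod p,\qquad\lvert a_\fp(f)\rvert\le2\sqrt{\Norm(\fp)}.
\end{equation}
If $\Norm(\fp)=p$, these conditions are incompatible. This proves (i). If $\Norm(\fp)=p^2$, they force $a_\fp(f)=\pm p\pm1$. As $\mathcal{F}$ is finite, (ii) follows from (i) and Lemma~\ref{lem:Chebotarev}.

Finally, an element of a transitive permutation group of degree $d$ has one fixed point on average, and at most $d$. So the primes with a factor of residue degree $1$ in $F$ have density at least $1/d$.
\end{proof}

\begin{remark}\label{rem:limits}
Two sets of primes separate Theorem~\ref{thm:main} from asymptotic FLT. The first consists of the exceptions in Theorem~\ref{thm:first} and Lemma~\ref{lem:Chebotarev}, which we show to be sparse but not finite. The second consists of the primes all of whose factors in $F$ have residue degree at least $3$. For these we do not know how to show that \eqref{eqn:ap} is rare. That problem resembles the open problem of the density of ordinary primes for modular forms of higher weight.
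\end{remark}

\section{Two generalizations}

Since \eqref{eqn:uniform} is uniform in $F$, the field may grow with the exponent. For the cyclotomic $\Z_\ell$-extension we obtain the following, with $\ell=3$ and Wieferich primes allowed.

\begin{theorem}
Let $\ell$ be any prime and $0<\theta<1/3$. For all but $O_{\ell,\theta}(X^{(4+3\theta)/5})$ primes $p\le X$, equation \eqref{eqn:Fermat} has no solution in the first case, at any prime above $p$, over any layer $\Q_{n,\ell}$ of degree $\ell^n\le p^\theta$.
\end{theorem}
\begin{proof}
For $X<p\le2X$ it suffices to consider the largest layer $F$ of degree $d\le(2X)^\theta$. Its conductor divides $\ell^2d$, so $\log D_F\ll_\ell d\log X$. Apply \eqref{eqn:uniform} with $K=X^{(2-\theta)/5}$.
\end{proof}

The equation enters Lemma~\ref{lem:Kummer} only through \eqref{eqn:power}, so we may also allow a coefficient.

\begin{theorem}
Let $F$ be totally real and $C\in F^\times$. For all but $O_{F,C}(X^{4/5})$ primes $p\le X$, every solution of $x^p+y^p=Cz^p$ in $F^\times$ has $x/y$ congruent to $0$, $1$, $-1$ or $\infty$ modulo each prime above $p$.
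\end{theorem}
\begin{proof}
Put $\tau=-x/y$, so that $1-\tau^p=C(z/y)^p$. Let $\fq\nmid p$ be a prime at which $\tau$ is integral and $1+\tau+\cdots+\tau^{p-1}$ is not a unit. Then $\tau$ has order $p$ modulo $\fq$. So $1-\tau$ is a unit at $\fq$, and $\Norm(\fq)>p$. For large $p$ this implies $\ord_\fq(C)=0$, and \eqref{eqn:power} follows. Now apply Lemmas~\ref{lem:size} and~\ref{lem:Kummer} and Theorem~\ref{thm:polylog} with $K=X^{2/5}$, as before.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHB} L.\ M.\ Adleman and D.\ R.\ Heath-Brown,
\emph{The first case of Fermat's last theorem},
Invent.\ Math.\ \textbf{79} (1985), 409--416.

\bibitem{Bachmann} H.\ Bachmann,
\emph{There are infinitely many non-Wolstenholme and non-Wieferich primes},
arXiv:2612.09531.

\bibitem{Blasius} D.\ Blasius,
\emph{Hilbert modular forms and the Ramanujan conjecture},
in Noncommutative Geometry and Number Theory, Vieweg, 2006, 35--56.

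\bibitem{Breuil} C.\ Breuil,
\emph{Groupes $p$-divisibles, groupes finis et modules filtr\'es},
Ann.\ of Math.\ \textbf{152} (2000), 489--549.

\bibitem{partial} E.\ Chen et al.,
\emph{Almost all primes are partially regular},
arXiv:2602.05090.

\bibitem{CES} I.\ Chen, A.\ Efemwonkieke and D.\ Sun,
\emph{Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$},
arXiv:2203.07870.

\bibitem{DR} P.\ Deligne and K.\ A.\ Ribet,
\emph{Values of abelian $L$-functions at negative integers over totally real fields},
Invent.\ Math.\ \textbf{59} (1980), 227--286.

\bibitem{EVG} P.\ Elbaz-Vincent and H.\ Gangl,
\emph{On poly(ana)logs I},
Compositio Math.\ \textbf{130} (2002), 161--210.

\bibitem{Fischler} S.\ Fischler,
\emph{Linear independence of odd zeta values using Siegel's lemma},
arXiv:2109.10136.

\bibitem{Fouvry} \'E.\ Fouvry,
\emph{Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de Fermat},
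Invent.\ Math.\ \textbf{79} (1985), 383--407.

\bibitem{FK} N.\ Freitas and A.\ Kraus,
\emph{Asymptotic Fermat over almost all real quadratic fields},
arXiv:2612.28053.

\bibitem{FKS} N.\ Freitas, A.\ Kraus and S.\ Siksek,
\emph{On asymptotic Fermat over $\Z_p$-extensions of $\Q$},
Algebra Number Theory \textbf{14} (2020), 2571--2574.

\bibitem{FLHS} N.\ Freitas, B.\ V.\ Le Hung and S.\ Siksek,
\emph{Elliptic curves over real quadratic fields are modular},
Invent.\ Math.\ \textbf{201} (2015), 159--206.

\bibitem{FS1} N.\ Freitas and S.\ Siksek,
\emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields},
Compositio Math.\ \textbf{151} (2015), 1395--1415.

\bibitem{FS2} N.\ Freitas and S.\ Siksek,
\emph{Fermat's Last Theorem over some small real quadratic fields},
Algebra Number Theory \textbf{9} (2015), 875--895.

\bibitem{Kraus} A.\ Kraus,
\emph{Remarques sur le premier cas du th\'eor\`eme de Fermat sur les corps de nombres},
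arXiv:1410.0546.

\bibitem{Matsusaka} T.\ Matsusaka,
\emph{One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero},
arXiv:2611.36287.

\bibitem{Raynaud} M.\ Raynaud,
\emph{Sch\'emas en groupes de type $(p,\ldots,p)$},
Bull.\ Soc.\ Math.\ France \textbf{102} (1974), 241--280.

\bibitem{Ribenboim} P.\ Ribenboim,
\emph{13 Lectures on Fermat's Last Theorem},
Springer, 1979.

\bibitem{Serre} J.-P.\ Serre,
\emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev},
Publ.\ Math.\ IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Skinner} C.\ Skinner,
\emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms},
Doc.\ Math.\ \textbf{14} (2009), 241--258.

\bibitem{Wiles} A.\ Wiles,
\emph{The Iwasawa conjecture for totally real fields},
Ann.\ of Math.\ \textbf{131} (1990), 493--540.

\end{thebibliography}
\end{document}
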